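\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[total={170mm,239mm},includehead,includefoot,centering]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\supp}{supp}
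\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}

\title{Korobov lattices and roots of small polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $d$-tuples produced by a linear congruential generator lie on a translate of a Korobov lattice, whose quality is measured by the spectral test. We prove that, for a random multiplier and any sequence of moduli tending to infinity, these lattices equidistribute in the space of all lattices, and that different dimensions become independent. This determines the limit law of the spectral test in every dimension. It also shows that every large modulus has multipliers which are almost optimal in all dimensions up to a given bound. For prime moduli the multiplier may be restricted to primitive roots. The same approach yields the limiting gap distribution of the real algebraic numbers of any fixed degree, extending Hall's law for Farey fractions.
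\end{abstract}

\maketitle

\section{Introduction}

Let $m\geq1$ and $d\geq2$ be integers. We identify the vector $(h_0,\dots,h_{d-1})\in\R^d$ with the polynomial $P(X)=h_0+h_1X+\dots+h_{d-1}X^{d-1}$. Given $a\in\Z$, the integer polynomials that vanish at $a$ modulo $m$ form a sublattice of index $m$,
\begin{equation}
\cL_d(a,m):=\{P\in\Z^d: P(a)\equiv0 \bmod m\}.
\end{equation}
Its dual is the \emph{Korobov lattice}
\begin{equation}\label{eq:korobov}
\Z^d+\Z\,\frac{(1,a,\dots,a^{d-1})}{m},
\end{equation}
which supplies the nodes of Korobov's integration rules \cite{Korobov}. The same lattice governs the linear congruential generator $x_{j+1}\equiv ax_j+c \bmod m$. All tuples $m^{-1}(x_j,\dots,x_{j+d-1})$ lie in one translate of \eqref{eq:korobov}, cf.\ \cite{Marsaglia}. They are thus confined to parallel hyperplanes at mutual distance $1/\ell(\cL_d(a,m))$, where $\ell(\Lambda)$ denotes the Euclidean length of a shortest nonzero vector of $\Lambda$. The computation of this distance for $d=2,3,\dots$ is the \emph{spectral test} of Coveyou and MacPherson \cite{CM}. Following Knuth \cite[\S3.3.4]{Knuth}, we record its outcome by the figure of merit
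\begin{equation}
M_d(a,m):=\frac{\omega_d\,\ell(\cL_d(a,m))^d}{m},
\end{equation}
with $\omega_d$ the volume of the unit ball in $\R^d$.

For prime $m$, the order of magnitude of $M_d$ follows from a classical counting argument. A nonzero polynomial has at most $d-1$ roots, so the proportion of multipliers $a$ with $M_d(a,m)\leq\sigma$ is $O(\sigma)$, while Minkowski's theorem bounds $M_d$ from above. The problem we address is to find the actual distribution of $M_2,M_3,\dots$, and more generally of the lattices themselves, as $a$ varies and $m$ is large.

In dimension two the $\cL_2(a,m)$ are Hecke points, whose equidistribution is classical. In higher dimensions equidistribution is known for the family of all sublattices of index $m$ \cite{COU,EO,GM}, and for the family in which $(1,a,\dots,a^{d-1})$ is replaced by a vector of independent residues, see \cite{EMSS}. Those families have at least about $m^{d-1}$ members, whereas Korobov's has only $m$. It has been explored in extensive computer searches, such as \cite{FM,LEcuyer}. To our knowledge, however, no limit law was known for any $d\geq3$. Nor was it known whether the best possible value of $M_d$ can be approached for every large modulus.

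Our approach comes from the work of Marklof and Vinogradov on directions in hyperbolic lattices \cite{MV}, which builds on \cite{MS}. They rewrite the number of points that a random observer finds in a shrinking window as the number of points of a moving lattice in a fixed set. A limit law follows once the orbit of the moving lattice, in their case a large sphere or horosphere, is shown to equidistribute. In our setting the points are the roots of integer polynomials, and the observer is the residue class $a$. The method applies because passing from $a$ to $a+1$ amounts to the substitution $P(X)\mapsto P(X-1)$, which is unipotent. The lattices $\cL_d(a,m)$ therefore lie on one closed unipotent orbit. For $d\geq 3$ this orbit is not a horosphere, and the mixing argument of \cite{MV} has to be replaced by Ratner's theory \cite{Ratner,MozesShah}.

Let $\cX_d$ be the space of lattices of covolume one in $\R^d$, with its $\SL(d,\R)$-invariant probability measure $\mu_d$. We draw the multiplier from a set $\cM_m\subset\{0,\dots,m-1\}$ of one of the following two types.
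\begin{itemize}
\item[(A)] The modulus $m$ is arbitrary, and $\cM_m$ consists of all $a\in[\tau_1m,\tau_2m)$ with $a\equiv b \bmod k$. Here $0\leq\tau_1<\tau_2\leq1$, $b\in\Z$ and $k\in\N$ are fixed.
\item[(B)] The modulus $m$ is prime, and $\cM_m$ is the set of primitive roots.
\end{itemize}
These include the set of all multipliers. They also include the multipliers of maximal period in the cases most used in practice, namely $a\equiv1\bmod4$ for $m=2^e$ and $c$ odd, and primitive roots for $m$ prime and $c=0$.

\begin{thm}\label{th:main}
Fix $N\geq2$, and let $a$ be uniformly distributed in a set $\cM_m$ of type {\rm(A)} or {\rm(B)}. As $m\to\infty$, the law of
\begin{equation}\label{eq:tuple}
\big(m^{-1/2}\cL_2(a,m),\dots,m^{-1/N}\cL_N(a,m)\big)\in\cX_2\times\dots\times\cX_N
\end{equation}
converges weakly to $\mu_2\times\dots\times\mu_N$. In particular, for all $\sigma_2,\dots,\sigma_N>0$,
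\begin{equation}\label{eq:spectral}
\lim_{m\to\infty}\frac{\#\{a\in\cM_m: M_d(a,m)\leq\sigma_d\ \ \forall d\}}{\#\cM_m}=\prod_{d=2}^NF_d(\sigma_d),
\end{equation}
where $F_d(\sigma):=\mu_d(\{\Lambda:\omega_d\,\ell(\Lambda)^d\leq\sigma\})$. The function $F_d$ is continuous and satisfies
\begin{equation}\label{eq:Fbounds}
\theta-\tfrac12\theta^2\leq F_d(\sigma)\leq\theta,\qquad\theta=\frac{\sigma}{2\zeta(d)}.
\end{equation}
\end{thm}

Since duality preserves $\mu_d$, the rescaled Korobov lattices \eqref{eq:korobov} equidistribute as well. The proof, which is completed in Section \ref{sec:modular}, gives no rate of convergence. We supplement the theorem in three directions.

\begin{itemize}
\item Every large modulus has multipliers that come arbitrarily close to Hermite's bound in all dimensions $2,\dots,N$ at once. Moreover, circulant graphs with generators $1,a,\dots,a^{d-1}$ obey the diameter law found in \cite{MScirc} for independent generators.
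\item For a prime $p$ we prove convergence of the first moment. Polynomials of degree less than $d$ with coefficients at most $cp^{1/d}$ have on average one root modulo $p$, however small the constant $c>0$.
\item The observer may be placed at a real number instead of a residue class. We then obtain the local statistics, and in particular the gap distribution, of the real algebraic numbers of degree $n$ and bounded height. These sequences were introduced by Brown and Mahler \cite{BM} as analogues of the Farey fractions, and their macroscopic density was found by Kaliada \cite{Kaliada}. The gap distribution is due to Hall \cite{Hall} for $n=1$ (see \cite{AGM} for recent work on rational points in higher dimensions), and appears to be new for every $n\geq2$. The equidistribution statement needed here is a case of a theorem of Shah \cite{Shah}, whose use for Diophantine statistics on curves was pointed out by Athreya and Ghosh \cite{AG}.
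\end{itemize}

Section \ref{sec:prelim} fixes notation and recalls the mean value formulas. Section \ref{sec:equi} proves one equidistribution theorem that serves both kinds of observer, and Section \ref{sec:primitive} extends it to primitive roots. The modular observer is treated in Sections \ref{sec:modular} and \ref{sec:moment}, and the real observer in Section \ref{sec:real}. The Appendix proves \eqref{eq:Fbounds} and estimates the proportion of multipliers that pass Knuth's criterion.

\section{Polynomials and lattices}\label{sec:prelim}

We identify $\cX_d$ with $\SL(d,\R)/\SL(d,\Z)$ by associating the lattice $g\Z^d$ to the coset of $g$. For $s\in\R$ and $r>0$, define elements of $\SL(d,\R)$ by
\begin{equation}
u(s)P(X):=P(X+s),\qquad\Phi(r):=r^{-1/d}\diag(r,1,\dots,1).
\end{equation}
Thus $u(s)=\exp(s\partial)$, where $\partial$ denotes differentiation. This is a unipotent one-parameter group, and $u(s)\in\SL(d,\Z)$ for $s\in\Z$. Since $\Phi(m)\Z^d=m^{-1/d}\cL_d(0,m)$, we have
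\begin{equation}\label{eq:modlattice}
m^{-1/d}\cL_d(a,m)=u(-a)\Phi(m)\Z^d .
\end{equation}
With the factors in the opposite order, Taylor's formula gives
\begin{equation}\label{eq:reallattice}
\Phi(Q^d)u(x)P=\Big(Q^{d-1}P(x),\ \frac{P'(x)}{Q},\ \dots,\ \frac{P^{(d-1)}(x)}{(d-1)!\,Q}\Big).
\end{equation}

Write $\widehat\Lambda$ for the set of primitive vectors of $\Lambda$. For Borel functions $f\geq0$, Siegel's formulas \cite{Siegel} read
\begin{equation}\label{eq:siegel}
\int_{\cX_d}\sum_{y\in\Lambda\setminus\{0\}}f(y)\,d\mu_d=\int_{\R^d}f,\qquad
\int_{\cX_d}\sum_{y\in\widehat\Lambda}f(y)\,d\mu_d=\frac1{\zeta(d)}\int_{\R^d}f .
\end{equation}
In particular, almost every lattice has no nonzero point in a given null set. For $d\geq3$ we also have Rogers' formula \cite{Rogers},
\begin{equation}\label{eq:rogers}
\int_{\cX_d}\sum_{\substack{y,y'\in\widehat\Lambda\\ y'\neq\pm y}}f(y,y')\,d\mu_d=\frac1{\zeta(d)^2}\int_{\R^d\times\R^d}f .
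\end{equation}
By Mahler's criterion, the sets $\{\Lambda\in\cX_d:\ell(\Lambda)\geq\eps\}$ are compact.

To treat several dimensions together, we fix $N\geq2$ and put
\begin{equation}
G:=\prod_{d=2}^N\SL(d,\R),\qquad\Gamma:=\prod_{d=2}^N\SL(d,\Z),\qquad\mu:=\mu_2\times\dots\times\mu_N .
\end{equation}
We regard $u(s)$ and $\Phi(r)$ as elements of $G$, acting in every factor as above. By Moore's theorem, each unipotent element $\neq1$ of $\SL(d,\R)$ is mixing on $(\cX_d,\mu_d)$. Hence an element of $G$ whose components are all of this kind is ergodic on $(G/\Gamma,\mu)$.

\section{Equidistribution of long unipotent orbits}\label{sec:equi}

For real $r\geq1$ and $m\in\N$, let $\nu_{r,m}$ be the probability measure on $G/\Gamma$ given by
\begin{equation}
\int f\,d\nu_{r,m}:=\frac1m\int_0^mf\big(\Phi(r)u(s)\Phi(m)\Gamma\big)\,ds .
\end{equation}
By \eqref{eq:modlattice} the integrand has period $m$. Thus $\nu_{r,m}$ is the invariant measure on a periodic orbit of the unipotent group
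\begin{equation}
U_r(s):=\Phi(r)u(s)\Phi(r)^{-1}.
\end{equation}

\begin{thm}\label{th:equi}
The measures $\nu_{r,m}$ converge weakly to $\mu$ as $rm\to\infty$.
\end{thm}

We will use three published results, in the following forms.

\begin{itemize}
\item[(KM)] Kleinbock and Margulis \cite[Theorem 5.2]{KM}. For each $d$ there are $C,\kappa>0$ with the following property. Let $U(s)$ be a unipotent one-parameter subgroup of $\SL(d,\R)$, let $\Lambda\in\cX_d$, and let $I$ be a bounded interval. Suppose that $\sup_{s\in I}\covol(U(s)\Delta)\geq1$ for every nonzero primitive subgroup $\Delta\subset\Lambda$, the covolume being taken in the real span. Then $|\{s\in I:\ell(U(s)\Lambda)<\eps\}|\leq C\eps^\kappa|I|$ for all $\eps>0$.
\item[(MS)] Mozes and Shah \cite[Theorem 1.1]{MozesShah}. Let $\Gamma$ be a lattice in a connected Lie group $G$. Let $\nu_i$ be probability measures on $G/\Gamma$, each invariant and ergodic under a unipotent one-parameter subgroup $U^{(i)}$, which converge weakly to a probability measure $\nu$. Let $S$ be the stabilizer of $\nu$ in $G$, and let $z\in\supp\nu$. Then $\supp\nu=Sz$. Suppose further that $g_i\to1$, that $g_iz\in\supp\nu_i$, and that the $U^{(i)}$-orbit of $g_iz$ is equidistributed with respect to $\nu_i$. Then $\supp\nu_i\subset g_iSz$ for all large $i$.
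\item[(BD)] Borel's density theorem, see \cite[\S4.7]{Morris}. The Zariski closure of a lattice in a closed connected subgroup $F\subset\SL(d,\R)$ contains every unipotent one-parameter subgroup of $F$.
\end{itemize}

Eskin and Oh \cite{EO} used (MS) in a similar spirit for the full family of Hecke points. Our task is to rule out escape of mass and concentration on smaller homogeneous spaces. This is done by the next two lemmas.

\begin{lem}\label{lem:tight}
The family $\{\nu_{r,m}:r\geq1,\ m\in\N\}$ is tight.
\end{lem}

\begin{proof}
It suffices to consider one factor $\cX_d$. Put $\Lambda=\Phi(rm)\Z^d$, so that the orbit is $U_r(s)\Lambda$. As $\partial$ consists of a single Jordan block, its invariant subspaces are the spaces $W_j$ of polynomials of degree less than $j$, with $0\leq j\leq d$. They are preserved by $\Phi(r)$, and hence are also the only $U_r$-invariant subspaces. For $j\geq1$ we have
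\begin{equation}
\covol(\Lambda\cap W_j)=(rm)^{1-j/d}\geq1 .
\end{equation}
There are finitely many primitive subgroups $\Delta\subset\Lambda$ of covolume less than one, and we have just seen that none of them spans an invariant subspace. For each of them the Pl\"ucker vector of $U_r(s)\Delta$ is a nonconstant polynomial in $s$. The hypothesis of (KM) therefore holds on $I=[0,lm]$ once $l\in\N$ is large enough. By periodicity, $\nu_{r,m}(\{\ell<\eps\})\leq C\eps^\kappa$, and Mahler's criterion concludes the proof.
\end{proof}

The second lemma is a variant of the linear-algebraic lemma in \cite{Shah}. We give a direct proof by Lagrange interpolation. Let $\GL(d,\R)$ act on $V=\bigwedge^j\fsl(d,\R)$ through the adjoint representation, so that scalar matrices act trivially.

\begin{lem}\label{lem:linear}
Suppose that $w\in V$ is fixed by all $u(s)$, and that $\Phi(r)w$ stays bounded as $r\to\infty$. Then $w$ is fixed by $\SL(d,\R)$.
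\end{lem}

\begin{proof}
For $b\in\R$ and a polynomial $R\in\R^d$, let $\pi_{b,R}$ be the linear map $P\mapsto P(b)R$. If $R(b)=1$ this is a projection, and we set
\begin{equation}
\Psi_{b,R}(r):=1+(r-1)\pi_{b,R}.
\end{equation}
Up to a scalar, $\Psi_{b,1}(r)$ equals $u(-b)\Phi(r)u(b)$. By hypothesis, $\Psi_{b,1}(r)w$ is therefore bounded as $r\to\infty$. From $\pi_{b,R}\,\pi_{b,1}=\pi_{b,R}$ we compute
\begin{equation}
\Psi_{b,R}(r)\Psi_{b,1}(r)^{-1}=1+(1-r^{-1})(\pi_{b,R}-\pi_{b,1}),
\end{equation}
and this converges to a unipotent matrix. Hence $\Psi_{b,R}(r)w$ is bounded as $r\to\infty$, for every $b$ and every $R$ with $R(b)=1$.

Now take distinct real numbers $b_1,\dots,b_d$, and let $R_1,\dots,R_d$ be the Lagrange basis, so that $R_i(b_l)=\delta_{il}$. The maps $\Psi_{b_i,R_i}(r)$ are diagonal in this basis, and their product is the scalar $r$. Decompose $w$ into joint eigenvectors, on which $\Psi_{b_i,R_i}(r)$ acts by $r^{\kappa_i}$. Every nonzero component has $\kappa_i\leq0$ for all $i$, by boundedness, and it has $\kappa_1+\dots+\kappa_d=0$. So all $\kappa_i$ vanish, and $w$ is annihilated by the element $\pi_{b_1,R_1}$ of $\mathfrak{gl}(d,\R)$.

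It follows that $\pi_{b,R}$ annihilates $w$ whenever $R$ has degree $d-1$ and $d-1$ distinct real roots, all different from $b$. These $R$ form a nonempty open set, so by linearity the same holds for all $R$. The evaluations at the points $b\in\R$ span the dual of $\R^d$. Hence the maps $\pi_{b,R}$ span $\mathfrak{gl}(d,\R)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:equi}]
By Lemma \ref{lem:tight} we may assume that $r_im_i\to\infty$ and that $\nu_i:=\nu_{r_i,m_i}$ converges to a probability measure $\nu$. We must show that $\nu=\mu$.

\emph{Step 1: one factor.} In this step we project to $\cX_d$, and write $G=\SL(d,\R)$ and $\Gamma=\SL(d,\Z)$. Let $S$ be the stabilizer of $\nu$, and fix $z=g\Gamma\in\supp\nu$. There are $g_i\to1$ with $g_iz\in\supp\nu_i$. This means that
\begin{equation}\label{eq:gi}
g_ig=\Phi(r_i)u(s_i)\Phi(m_i)\gamma_i
\end{equation}
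for some $s_i\in\R$ and $\gamma_i\in\Gamma$. Every point of a periodic orbit is equidistributed. So (MS) shows that $\supp\nu=Sz$, and that $g_i^{-1}U_{r_i}(s)g_iz\in Sz$ for all $s$ when $i$ is large. The stabilizer of $z$ is countable, so $g_i^{-1}U_{r_i}(s)g_i\in S$ for uncountably many $s$. As $S$ is closed, this holds for all $s$.

Let $F$ be the identity component of $g^{-1}Sg$. Then $F\cap\Gamma$ is a lattice in $F$. Let $\mathfrak f\subset\fsl(d,\R)$ be the Lie algebra of the Zariski closure of $F\cap\Gamma$. It is a rational subspace. By (BD), this Zariski closure contains the unipotent groups $(g_ig)^{-1}U_{r_i}(s)g_ig$ for large $i$. In particular $j:=\dim\mathfrak f\geq1$. Choose a nonzero vector $v$ on the line $\bigwedge^j\mathfrak f$ that belongs to the lattice $V_\Z:=\bigwedge^j\fsl(d,\Z)$. A unipotent group that preserves a line fixes it pointwise, so $U_{r_i}(s)$ fixes $g_igv$. By \eqref{eq:gi}, this says that
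\begin{equation}
w_i:=\Phi(m_i)\gamma_iv
\end{equation}
is fixed by all $u(s)$. We may therefore drop $u(s_i)$ when applying \eqref{eq:gi} to $v$, and obtain
\begin{equation}\label{eq:bounded}
\Phi(r_im_i)\gamma_iv=g_igv\longrightarrow gv .
\end{equation}

Let $V^l$, $l\in\Z$, be the subspace of $V$ on which $\Phi(r)$ acts by $r^l$. The lattice $V_\Z$ is the direct sum of its intersections with the $V^l$, and it contains $\gamma_iv$. For $l\geq1$, the component of $\gamma_iv$ in $V^l$ is thus a lattice vector, and by \eqref{eq:bounded} it has size $O((r_im_i)^{-l})$. It vanishes for large $i$. For such $i$ we have $w_i\in\bigoplus_{l\leq0}V^l$, so Lemma \ref{lem:linear} applies to $w_i$.

We conclude that $w_i$, and hence $v$, is fixed by $G$. Then $\mathfrak f$ is a nonzero ideal, so $F\cap\Gamma$ is Zariski dense in $G$. This group normalizes the Lie algebra of $F$, which is therefore a nonzero ideal as well. Hence $S=G$ and $\nu=\mu_d$.

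\emph{Step 2: the product.} Return to the product group $G$. By (MS), $\nu$ is supported on a single orbit of its stabilizer $S$, and by Step 1 it projects to $\mu_d$ in each factor. The Lie algebra $\mathfrak s$ of $S$ must then project onto $\fsl(d,\R)$, since otherwise the image of the orbit would be a $\mu_d$-null set. The algebras $\fsl(d,\R)$, $2\leq d\leq N$, are simple and pairwise non-isomorphic. By Goursat's lemma, $\mathfrak s$ is their full direct sum. Thus $S=G$ and $\nu=\mu$.
\end{proof}

We now specialize to our two observers. For the first, put
\begin{equation}
z_{a,m}:=u(-a)\Phi(m)\Gamma\in G/\Gamma .
\end{equation}
By \eqref{eq:modlattice} this is the point \eqref{eq:tuple}, and it depends only on $a$ modulo $m$.

\begin{cor}\label{cor:modular}
If $\cM_m$ is of type {\rm(A)}, then $\eta_m:=(\#\cM_m)^{-1}\sum_{a\in\cM_m}\delta_{z_{a,m}}$ converges weakly to $\mu$.
\end{cor}

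\begin{proof}
There is $c>0$ such that $\#\cM_m\geq cm$ for large $m$. Hence
\begin{equation}
\int_0^1u(s)_*\eta_m\,ds\leq c^{-1}\nu_{1,m}.
\end{equation}
As $u([0,1])$ is compact, the $\eta_m$ are tight. Let $\eta$ be a limit point. The sets $\cM_m$ and $\cM_m+k$ differ in at most two elements, so $\eta$ is invariant under $u(k)$. The probability measure $\int_0^1u(s)_*\eta\,ds$ is also $u(k)$-invariant, and by Theorem \ref{th:equi} it is at most $c^{-1}\mu$. It equals $\mu$ by ergodicity. But an ergodic measure is an extreme point among the invariant probability measures. Hence $u(s)_*\eta=\mu$ for almost every $s$, and so $\eta=\mu$.
\end{proof}

For a single factor, the next corollary is the case of the Veronese curve in Shah's theorem \cite{Shah}.

\begin{cor}\label{cor:real}
Let $x\in\R$ be random with an absolutely continuous law $\lambda$. As $r\to\infty$, the law of $(x,\Phi(r)u(x)\Gamma)$ converges weakly to $\lambda\times\mu$.
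\end{cor}

\begin{proof}
By approximation with step functions, it suffices to show that $\Phi(r)u(x)\Gamma$ equidistributes when $x$ is uniform in a bounded interval. Its law is then at most a constant multiple of $\nu_{r,1}$. So every limit point is a probability measure that is absolutely continuous with respect to $\mu$. Replacing $x$ by $x+1/r$ changes the law by $O(1/r)$ in total variation, and multiplies the point by $U_r(1/r)$. In each factor, $U_r(1/r)$ tends to the unipotent map $P\mapsto P+P'(0)$. Every limit point is invariant under this element of $G$, and so equals $\mu$ by ergodicity.
\end{proof}

\section{Equidistribution along primitive roots}\label{sec:primitive}

The primitive roots are not almost invariant under a shift, and their density need not be bounded below. We detect them by multiplicative characters.

\begin{thm}\label{th:primitive}
The conclusion of Corollary \ref{cor:modular} also holds for sets $\cM_m$ of type {\rm(B)}.
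\end{thm}

The proof rests on the following estimate. It combines the moment bound of Davenport and Erd\H os \cite{DE} with the fact that a unipotent map has only polynomially many distinguishable orbit segments. The scheme is that of Sarnak's deduction of M\"obius disjointness from Chowla's conjecture \cite{Sarnak}.

\begin{lem}\label{lem:character}
There is $\delta=\delta(N)>0$ such that, for every $f\in C_c^\infty(G/\Gamma)$, every prime $p$ and every nonprincipal character $\chi$ modulo $p$,
\begin{equation}\label{eq:character}
\sum_{a\bmod p}\chi(a)f(z_{a,p})\ll_fp^{1-\delta}.
\end{equation}
\end{lem}

\begin{proof}
Let $K$ be a large integer and put $\eps=K^{1-2N}$. There is a set $Y$ of $O(\eps^{-\dim G})$ points such that every point of $\supp f$ has the form $gy$ with $y\in Y$ and $\|g-1\|\leq\eps$. Let $\cC$ consist of the zero sequence and the sequences $(f(u(j_0-j)y))_{j=1}^K$, where $y\in Y$ and $1\leq j_0\leq K$. Then $\#\cC\ll K^B$ with $B=1+(2N-1)\dim G$.

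We claim that for every $z\in G/\Gamma$ there is $(c_j)\in\cC$ with
\begin{equation}\label{eq:approx}
f(u(-j)z)=c_j+O(K^{-1})\qquad(1\leq j\leq K).
\end{equation}
If the left side vanishes for all $j$, take the zero sequence. Otherwise $u(-j_0)z=gy$ for some $j_0$, with $g$ and $y$ as above. For $l=j_0-j$ we then have
\begin{equation}
u(-j)z=\big(u(l)gu(-l)\big)\,u(l)y .
\end{equation}
The entries of $u(\pm l)$ are $O(K^{N-1})$, so $\|u(l)gu(-l)-1\|\ll K^{2N-2}\eps=K^{-1}$. This proves the claim.

Now set $q=2B$ and $K=\lfloor p^{1/(2q)}\rfloor$, assuming as we may that $p$ is large. For $(c_j)\in\cC$ we have
\begin{equation}\label{eq:DE}
\sum_{a\bmod p}\Big|\sum_{j=1}^Kc_j\chi(a+j)\Big|^{2q}\ll K^qp+K^{2q}p^{1/2}\ll K^qp .
\end{equation}
To see this, expand the power. There are $O(K^q)$ tuples $(j_1,\dots,j_{2q})$ in which no value occurs exactly once, and for these we bound the sum over $a$ by $p$. For all other tuples the sum over $a$ is at most $2q\,p^{1/2}$ in modulus, by Weil's theorem \cite[Theorem 11.23]{IK}.

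Since $z_{a+j,p}=u(-j)z_{a,p}$, the sum in \eqref{eq:character} equals
\begin{equation}
\frac1K\sum_{a\bmod p}\sum_{j=1}^K\chi(a+j)f(u(-j)z_{a,p}).\end{equation}
By \eqref{eq:approx}, H\"older's inequality and \eqref{eq:DE}, this is
\begin{equation}
\ll\frac pK+\frac1K\sum_{a\bmod p}\max_{(c_j)\in\cC}\Big|\sum_{j=1}^Kc_j\chi(a+j)\Big|
\ll\frac pK+\frac pK\big(K^BK^q\big)^{1/(2q)}\ll pK^{-1/4}.
\end{equation}
The lemma follows with $\delta=1/(8q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:primitive}]
With M\"ob denoting the M\"obius function and $\varphi$ Euler's function, the indicator function of the primitive roots modulo $p$ is
\begin{equation}
\frac{\varphi(p-1)}{p-1}\sum_{e\mid p-1}\frac{\text{M\"ob}(e)}{\varphi(e)}\sum_{\chi\text{ of order }e}\chi(a).
\end{equation}
There are $\varphi(e)$ characters of order $e$, and $p-1$ has $p^{o(1)}$ divisors. For $f\in C_c^\infty(G/\Gamma)$, Lemma \ref{lem:character} therefore gives
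\begin{equation}
\frac1{\varphi(p-1)}\sum_{a\in\cM_p}f(z_{a,p})=\frac1{p-1}\sum_{a=1}^{p-1}f(z_{a,p})+O(p^{-\delta/2}).
\end{equation}
The right side tends to $\int f\,d\mu$ by Corollary \ref{cor:modular}. As the limit is a probability measure, weak convergence follows.
\end{proof}

\section{Root statistics for a modular observer}\label{sec:modular}

For a bounded set $\cA\subset\R^d$, the number of small polynomials with the root $a$ is
\begin{equation}
\cN_m(\cA,a):=\#\{P\in\Z^d\cap m^{1/d}\cA:\ P\neq0,\ P(a)\equiv0\bmod m\}.
\end{equation}

\begin{thm}\label{th:modular}
Let $\cM_m$ be of type {\rm(A)} or {\rm(B)}. For $2\leq d\leq N$, let $\cA_d\subset\R^d$ be bounded with boundary of measure zero, and let $l_d\in\Z_{\geq0}$. Then
\begin{equation}
\lim_{m\to\infty}\frac{\#\{a\in\cM_m:\cN_m(\cA_d,a)=l_d\ \ \forall d\}}{\#\cM_m}
=\prod_{d=2}^N\mu_d\big(\{\Lambda:\#(\Lambda\cap\cA_d\setminus\{0\})=l_d\}\big).
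\end{equation}
\end{thm}

\begin{proof}
The number $\cN_m(\cA_d,a)$ is the value of $\Lambda\mapsto\#(\Lambda\cap\cA_d\setminus\{0\})$ at the lattice \eqref{eq:modlattice}. This function is constant near every lattice that has no nonzero point on $\partial\cA_d$. By \eqref{eq:siegel} it is thus continuous almost everywhere. Now apply Corollary \ref{cor:modular} or Theorem \ref{th:primitive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The first assertion is Corollary \ref{cor:modular} together with Theorem \ref{th:primitive}. We have $M_d(a,m)=\omega_d\,\ell(m^{-1/d}\cL_d(a,m))^d$, and $\ell$ is continuous on $\cX_d$. By \eqref{eq:siegel}, almost no lattice meets a given sphere about the origin. Hence $F_d$ is continuous, and \eqref{eq:spectral} follows. The bounds \eqref{eq:Fbounds} are proved in the Appendix.
\end{proof}

Let $\gamma_d:=\max_{\Lambda\in\cX_d}\ell(\Lambda)^2$ be Hermite's constant. No multiplier can exceed the bound $\ell(\cL_d(a,m))\leq\gamma_d^{1/2}m^{1/d}$, and the searches in \cite{FM,LEcuyer} rank multipliers by how close they come to it in several dimensions at once.

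\begin{cor}
Let $\cM_m$ be of type {\rm(A)} or {\rm(B)}, and fix $N\geq2$ and $\eps>0$. For all large $m$, a proportion of the $a\in\cM_m$ that is bounded away from zero satisfies
\begin{equation}
\ell(\cL_d(a,m))>(1-\eps)\,\gamma_d^{1/2}m^{1/d}\qquad\text{for all }2\leq d\leq N .
\end{equation}
\end{cor}

\begin{proof}
The conditions define a nonempty open subset of $G/\Gamma$, which has positive measure.
\end{proof}

Let $C_d(a,m)$ be the graph on $\Z/m\Z$ in which $x$ is joined to $x\pm a^j$ for $0\leq j<d$. Denote by $\varrho(\Lambda)$ the covering radius of $\Lambda$ in the $\ell^1$-norm.

\begin{cor}
For $a$ uniform in a set $\cM_m$ of type {\rm(A)} or {\rm(B)}, the random variable $m^{-1/d}\diam C_d(a,m)$ converges in distribution to $\varrho(\Lambda)$, where $\Lambda$ has law $\mu_d$.
\end{cor}

\begin{proof}
We argue as in \cite{MScirc}. For $P\in\Z^d$, the graph distance from $0$ to $P(a)$ is the $\ell^1$-distance from $P$ to $\cL_d(a,m)$. So the diameter differs from $\varrho(\cL_d(a,m))$ by at most $d/2$. As $\varrho$ is continuous on $\cX_d$, the claim follows from Theorem \ref{th:main}.
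\end{proof}

\section{Convergence of the first moment for a modular observer}\label{sec:moment}

The counting function of Section \ref{sec:modular} is unbounded on $\cX_d$, so convergence of its mean needs a separate argument.

\begin{thm}\label{th:moment}
Let $\cA\subset\R^d$ be bounded with boundary of measure zero. As $p\to\infty$ through the primes,
\begin{equation}\label{eq:mean}
\frac1p\sum_{a\bmod p}\cN_p(\cA,a)\longrightarrow\vol\cA .
\end{equation}
In particular, if $\vol\cA>0$, the mean number of roots modulo $p$ of the nonzero polynomials in $\Z^d\cap p^{1/d}\cA$ tends to one.
\end{thm}

\begin{proof}
Let $n_t(\Lambda)$ be the number of nonzero points of $\Lambda$ of length at most $t$. Choose $T\geq1$ so that $\cA$ lies in the ball of radius $T$ about the origin. In terms of the successive minima $\ell_1\leq\dots\leq\ell_d$ of $\Lambda$, we have the standard estimate
\begin{equation}
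1+n_t(\Lambda)\asymp_d\prod_{i=1}^d\max(1,t/\ell_i).
\end{equation}
For $\Lambda\in\cX_d$ we also have $\ell_d\geq1$. If $\ell(\Lambda)\leq\eps\leq1$, then $n_\eps(\Lambda)\geq1$, and it follows that
\begin{equation}\label{eq:compare}
n_T(\Lambda)\ll_T\eps^{1-d}\,n_\eps(\Lambda).
\end{equation}

Put $\Lambda_a=p^{-1/d}\cL_d(a,p)$. There are $O(\eps^dp)$ nonzero integer polynomials of length at most $\eps p^{1/d}$. Each is nonzero modulo $p$ and so has at most $d-1$ roots. Hence $\sum_an_\eps(\Lambda_a)\ll\eps^dp$. By \eqref{eq:compare}, the residues $a$ with $\ell(\Lambda_a)\leq\eps$ contribute $O(\eps)$ to the left side of \eqref{eq:mean}, uniformly in $p$.

On $\{\ell>\eps\}$ the counting function is bounded and almost everywhere continuous. By Corollary \ref{cor:modular}, the contribution of the remaining $a$ converges to its integral over this set. Letting $\eps\to0$ and using \eqref{eq:siegel} gives \eqref{eq:mean}. The last assertion follows because $\#(\Z^d\cap p^{1/d}\cA)\sim p\vol\cA$.
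\end{proof}

\section{Root statistics for a real observer}\label{sec:real}

Fix $n\geq2$ and put $d=n+1$. The height $H(P)$ of a polynomial is the largest modulus of its coefficients. Let $\cF_Q$ be the set of real algebraic numbers of degree $n$ whose minimal polynomial in $\Z[X]$ has height at most $Q$. For $x\in\R$ define
\begin{equation}
\cK_x:=\Big\{(y_1,\dots,y_n)\in\R^n:H\Big(\sum_{j=1}^ny_j(X-x)^j\Big)\leq1\Big\},
\end{equation}
\begin{equation}
\rho(x):=\frac1{2\zeta(d)}\int_{\cK_x}|y_1|\,dy_1\cdots dy_n .
\end{equation}
The function $\rho$ is positive and continuous. After a linear change of variables of determinant one, Kaliada's theorem \cite{Kaliada} states that, for every bounded interval $I$ of positive length,
\begin{equation}\label{eq:kaliada}
\#(\cF_Q\cap I)\sim Q^d\int_I\rho(x)\,dx\qquad(Q\to\infty).
\end{equation}
The mean spacing is thus of order $Q^{-d}$. For a bounded interval $J$ we count
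\begin{equation}
\cN^\R_Q(J,x):=\#\big(\cF_Q\cap(x+Q^{-d}J)\big).
\end{equation}
The role of the fixed test set is played by the wedge
\begin{equation}
\cZ_x(J):=\{(y_0,\dots,y_n)\in\R^d:(y_1,\dots,y_n)\in\cK_x,\ y_1>0,\ -y_0/y_1\in J\},
\end{equation}
whose volume is $\zeta(d)\rho(x)|J|$.

\begin{thm}\label{th:real}
Let $\lambda$ be an absolutely continuous probability measure on $\R$. For all bounded intervals $J_1,\dots,J_q$ and all $l_1,\dots,l_q\in\Z_{\geq0}$,
\begin{equation}
\lim_{Q\to\infty}\lambda\big(\{x:\cN^\R_Q(J_i,x)=l_i\ \forall i\}\big)
=\int_\R\mu_d\big(\{\Lambda:\#(\widehat\Lambda\cap\cZ_x(J_i))=l_i\ \forall i\}\big)\,d\lambda(x).
\end{equation}
\end{thm}

\begin{proof}
We may assume that $\lambda$ has a bounded density of compact support. Let $\cN'_Q(J,x)$ be the number of pairs $(\pm P,\alpha)$, where $P\in\Z^d$ is primitive with $H(P)\leq Q$, and $\alpha\in x+Q^{-d}J$ is a root of $P$. This differs from $\cN^\R_Q(J,x)$ only through polynomials that are reducible or have degree less than $n$. There are $o(Q^d)$ of these \cite{vdW}, and each of their roots lies in $x+Q^{-d}J$ for a set of $x$ of measure $|J|Q^{-d}$. So the two counts agree with probability tending to one.

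Put $\Lambda=\Phi(Q^d)u(x)\Z^d$, $y=\Phi(Q^d)u(x)P$ and $\alpha=x+Q^{-d}\xi$. By \eqref{eq:reallattice}, $\cN'_Q(J,x)$ is the number of pairs $(\pm y,\xi)$ with $y\in\widehat\Lambda$ and $\xi\in J$ such that
\begin{equation}\label{eq:conditions}
H\Big(Q^{-d}y_0+\sum_{j=1}^ny_j(X-x)^j\Big)\leq1,\qquad
y_0+y_1\xi+\sum_{j=2}^nQ^{-d(j-1)}y_j\xi^j=0 .
\end{equation}
This description defines a function $\psi_Q(J;x,\Lambda)$ for all $(x,\Lambda)\in\R\times\cX_d$. For bounded $x$ and $Q\geq1$, the first condition bounds $y_1,\dots,y_n$, and the second then bounds $y_0$.

Call $(x,\Lambda)$ generic if no nonzero $y\in\Lambda$ satisfies $y_1=0$, or $(y_1,\dots,y_n)\in\partial\cK_x$, or $-y_0/y_1\in\bigcup_i\partial J_i$. By \eqref{eq:siegel} this holds $\lambda\times\mu_d$-almost everywhere. Suppose that $Q\to\infty$ and that $(x',\Lambda')$ tends to a generic pair $(x,\Lambda)$. Only finitely many vectors of $\Lambda'$ can satisfy \eqref{eq:conditions}, and we may follow them to the limit. For each of them, the polynomial in $\xi$ in \eqref{eq:conditions} converges, locally in $C^1$, to a nonconstant linear function $y_0+y_1\xi$. By genericity we eventually have
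\begin{equation}
\psi_Q(J_i;x',\Lambda')=\#(\widehat\Lambda\cap\cZ_x(J_i))\qquad(1\leq i\leq q).
\end{equation}
The theorem now follows from Corollary \ref{cor:real} and the continuous mapping theorem for a sequence of maps.
\end{proof}

We turn to gaps. Fix a compact interval $I$ of positive length, and list the elements of $\cF_Q\cap I$ as $\alpha_1<\dots<\alpha_L$. Put
\begin{equation}
E_x(\sigma):=\mu_d\big(\{\Lambda:\widehat\Lambda\cap\cZ_x((0,\sigma])=\emptyset\}\big),\qquad
E(\sigma):=\int_IE_x(\sigma)\,dx .
\end{equation}

\begin{thm}\label{th:gaps}
The function $E$ is continuously differentiable on $(0,\infty)$, and for every $\sigma>0$,
\begin{equation}\label{eq:gaps}
\lim_{Q\to\infty}\frac{\#\{j<L:Q^d(\alpha_{j+1}-\alpha_j)>\sigma\}}{L}=\frac{-E'(\sigma)}{\int_I\rho(x)\,dx}.
\end{equation}
The right side is the tail of a probability distribution on $(0,\infty)$. This distribution has a bounded density, and gives positive mass to every interval $(0,\sigma)$.
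\end{thm}

The last property is in contrast with Hall's distribution for $n=1$, whose support is bounded away from zero.

\begin{proof}
We use the usual passage from voids to gaps, cf.\ \cite{Marklof}. The convex function
\begin{equation}
E^Q(\sigma):=Q^{-d}\sum_{j<L}\max\big(Q^d(\alpha_{j+1}-\alpha_j)-\sigma,\,0\big)
\end{equation}
is the measure of the set of $x\in[\alpha_1,\alpha_L)$ with $\cN^\R_Q((0,\sigma],x)=0$. By \eqref{eq:kaliada}, $\alpha_1$ and $\alpha_L$ tend to the endpoints of $I$. Theorem \ref{th:real} thus gives $E^Q(\sigma)\to E(\sigma)$. Hence $E$ is convex, and the right derivative of $E^Q$ converges to $E'$ wherever $E'$ exists. Together with \eqref{eq:kaliada}, this proves \eqref{eq:gaps} at all such points.

The shears $y_0\mapsto y_0-ty_1$ preserve $\mu_d$ and translate the interval $J$ in $\cZ_x(J)$. By inclusion and exclusion, for $0<h<\sigma$ the second difference $E_x(\sigma-h)-2E_x(\sigma)+E_x(\sigma+h)$ is therefore the probability that $\widehat\Lambda$ misses $\cZ_x((0,\sigma-h])$ but meets both $\cZ_x((-h,0])$ and $\cZ_x((\sigma-h,\sigma])$. By \eqref{eq:rogers} this is at most $\rho(x)^2h^2$. It follows that $E'$ exists everywhere and is Lipschitz, with constant at most $\int_I\rho^2$.

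Finally, let $Z=\#(\widehat\Lambda\cap\cZ_x((0,\sigma]))$ and $\theta=\rho(x)\sigma$. By \eqref{eq:siegel} and \eqref{eq:rogers}, the means of $Z$ and $Z(Z-1)$ are $\theta$ and $\theta^2$. In particular $Z\geq2$ with positive probability, and so
\begin{equation}
1-\theta<E_x(\sigma)\leq1-\theta+\tfrac12\theta^2 .
\end{equation}
Hence $E'(0+)=-\int_I\rho$, and the strict inequality shows that $E'$ is not constant on any interval $(0,\sigma)$. Since $E$ is bounded and convex, $E'(\sigma)\to0$ as $\sigma\to\infty$. This completes the proof.
\end{proof}

\begin{remark}
Brown and Mahler \cite{BM} also include the algebraic numbers of degree less than $n$ in their sequence. There are only $O(Q^n)$ of these, so Theorems \ref{th:real} and \ref{th:gaps} hold unchanged with that convention.
\end{remark}

\appendix
\section{Bounds for the limit distribution}

We prove \eqref{eq:Fbounds}. Let $Z$ be the number of pairs $\pm y\in\widehat\Lambda$ in the closed ball of volume $\sigma$ about the origin, so that $F_d(\sigma)=\mu_d(\{Z\geq1\})$. By \eqref{eq:siegel} the mean of $Z$ is $\theta=\sigma/(2\zeta(d))$, which gives the upper bound. For $d\geq3$ the mean of $Z(Z-1)$ is $\theta^2$ by \eqref{eq:rogers}. The lower bound follows because the indicator of $\{Z\geq1\}$ is at least $Z-\frac12Z(Z-1)$.

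For $d=2$, a lattice of covolume one cannot contain two independent vectors of length less than one. So $Z\leq1$ for $\sigma<\pi$, and we recover the classical formula
\begin{equation}
F_2(\sigma)=\theta=\frac{3\sigma}{\pi^2}\qquad(0<\sigma\leq\pi).
\end{equation}
For $\sigma>\pi$ we have $F_2(\sigma)\geq3/\pi>\frac12\geq\theta-\frac12\theta^2$. This proves \eqref{eq:Fbounds} in all cases.

Knuth \cite[\S3.3.4]{Knuth} proposes to accept a multiplier if $M_d\geq0.1$ for $2\leq d\leq6$. By Theorem \ref{th:main} and the bounds above, the proportion of accepted multipliers in any family of type (A) or (B) converges to
\begin{equation}
\prod_{d=2}^6\big(1-F_d(0.1)\big)\in[0.802,\,0.806].
\end{equation}

\begin{thebibliography}{99}

\bibitem{AGM} G. Aggarwal, A. Ghosh and J. Marklof, Fine-scale statistics for $\mathbb Q^n$, arXiv:2606.09591.

\bibitem{AG} J. S. Athreya and A. Ghosh, The Erd\H os--Sz\"usz--Tur\'an distribution for equivariant processes, Enseign. Math. 64 (2018).

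\bibitem{BM} H. Brown and K. Mahler, A generalization of Farey sequences: some exploration via the computer, J. Number Theory 3 (1971).

\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, Hecke operators and equidistribution of Hecke points, Invent. Math. 144 (2001).

\bibitem{CM} R. R. Coveyou and R. D. MacPherson, Fourier analysis of uniform random number generators, J. ACM 14 (1967).

\bibitem{DE} H. Davenport and P. Erd\H os, The distribution of quadratic and higher residues, Publ. Math. Debrecen 2 (1952).

\bibitem{EMSS} M. Einsiedler, S. Mozes, N. Shah and U. Shapira, Equidistribution of primitive rational points on expanding horospheres, Compos. Math. 152 (2016).

\bibitem{EO} A. Eskin and H. Oh, Ergodic theoretic proof of equidistribution of Hecke points, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem{FM} G. S. Fishman and L. R. Moore, An exhaustive analysis of multiplicative congruential random number generators with modulus $2^{31}-1$, SIAM J. Sci. Statist. Comput. 7 (1986).

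\bibitem{GM} D. Goldstein and A. Mayer, On the equidistribution of Hecke points, Forum Math. 15 (2003).

\bibitem{Hall} R. R. Hall, A note on Farey series, J. London Math. Soc. (2) 2 (1970).

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{Kaliada} D. Kaliada (Koleda), On the density function of the distribution of real algebraic numbers, J. Th\'eor. Nombres Bordeaux 29 (2017); arXiv:1405.1627.

\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, Flows on homogeneous spaces and Diophantine approximation on manifolds, Ann. of Math. 148 (1998).

\bibitem{Knuth} D. E. Knuth, \emph{The Art of Computer Programming, Vol. 2: Seminumerical Algorithms}, 3rd ed., Addison-Wesley, 1998.

\bibitem{Korobov} N. M. Korobov, Properties and calculation of optimal coefficients, Dokl. Akad. Nauk SSSR 132 (1960).

\bibitem{LEcuyer} P. L'Ecuyer, Tables of linear congruential generators of different sizes and good lattice structure, Math. Comp. 68 (1999).

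\bibitem{Marklof} J. Marklof, Distribution modulo one and Ratner's theorem, in \emph{Equidistribution in Number Theory, an Introduction}, Springer, 2007.

\bibitem{MS} J. Marklof and A. Str\"ombergsson, The distribution of free path lengths in the periodic Lorentz gas and related lattice point problems, Ann. of Math. 172 (2010).

\bibitem{MScirc} J. Marklof and A. Str\"ombergsson, Diameters of random circulant graphs, Combinatorica 33 (2013).

\bibitem{MV} J. Marklof and I. Vinogradov, Directions in hyperbolic lattices, J. Reine Angew. Math. 740 (2018).

\bibitem{Marsaglia} G. Marsaglia, Random numbers fall mainly in the planes, Proc. Nat. Acad. Sci. U.S.A. 61 (1968).

\bibitem{Morris} D. W. Morris, \emph{Ratner's Theorems on Unipotent Flows}, University of Chicago Press, 2005.

\bibitem{MozesShah} S. Mozes and N. Shah, On the space of ergodic invariant measures of unipotent flows, Ergodic Theory Dynam. Systems 15 (1995).

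\bibitem{Ratner} M. Ratner, On Raghunathan's measure conjecture, Ann. of Math. 134 (1991).

\bibitem{Rogers} C. A. Rogers, Mean values over the space of lattices, Acta Math. 94 (1955).

\bibitem{Sarnak} P. Sarnak, Three lectures on the M\"obius function, randomness and dynamics, lecture notes, Institute for Advanced Study.

\bibitem{Shah} N. A. Shah, Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation, Invent. Math. 177 (2009).

\bibitem{Siegel} C. L. Siegel, A mean value theorem in geometry of numbers, Ann. of Math. 46 (1945).

\bibitem{vdW} B. L. van der Waerden, Die Seltenheit der reduziblen Gleichungen und der Gleichungen mit Affekt, Monatsh. Math. Phys. 43 (1936).

\end{thebibliography}

\end{document}
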